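\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corAone}{Corollary A.1}
\newtheorem*{corAtwo}{Corollary A.2}
\newtheorem*{thmB}{Theorem B}

\newcommand\bZ{\mathbb Z}
\newcommand\bQ{\mathbb Q}
\newcommand\bC{\mathbb C}
\newcommand\bF{\mathbb F}
\newcommand\bP{\mathbb P}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\cC{\mathcal C}
\newcommand\cO{\mathcal O}
\newcommand\cT{\mathcal T}
\newcommand\cA{\mathcal A}
\newcommand\fN{\mathfrak N}
\newcommand\fg{\mathfrak g}
\DeclareMathOperator{\Sel}{Sel}
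\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The separation of Galois sections by small primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective curve of genus $g\geq2$ over a number field $K$.
Let $Q$ be the product of the rational primes which divide $2g-2$, ramify in $K$,
or lie below a prime of bad reduction of $X$.
We prove that a locally geometric section of $\pi_1(X)\to G_K$ is determined up to
conjugacy by its reductions at the good primes of norm at most
$(c\,[K:\bQ]\log Q)^{\kappa}$, where $c$ and $\kappa$ depend only on $g$.
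No height enters the bound.
As a consequence, the number of such sections is bounded quasi-polynomially in
$Q^{[K:\bQ]}$.
The main step shows that local systems of bounded rank, defined over number fields
of small degree, separate the points of $X$ over prime fields.
The only analytic input is the zero-free half-plane for Dedekind zeta functions
recently obtained by Liu.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective curve of genus $g\geq 2$ over a number field $K$.
Grothendieck's section conjecture predicts that $X(K)$ is in bijection with the set
of conjugacy classes of sections of $\pi_1(X)\to G_K$ (cf. \cite{Stix}).
A section is called a Selmer section if it comes from a point of $X(K_v)$ at every
finite prime $v$. Such a section $s$ has a reduction $\red_v(s)$ at each good prime,
just as a rational point does.
Several other properties of rational points have been extended to Selmer sections.
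Betts and Stix \cite{Betts-Stix}, building on \cite{Lawrence-Venkatesh}, proved that
the Selmer sections have finite image in each $X(K_v)$ when $K$ has no CM subfield.
Porowski \cite{Porowski1} proved that a Selmer section is determined by its
reductions on a set of primes of density one. In \cite{Porowski2} he extended this to
sets of strongly positive density and to certain infinite sets of density zero.

We consider the problem of separating sections by a finite set of primes which is
bounded in advance.
Its model is Serre's theorem that, under the generalized Riemann hypothesis, two
non-isogenous elliptic curves over $\bQ$ have different Frobenius traces at a prime
which is polylogarithmic in their conductors \cite[\S 8]{Serre}.
The same bound is expected for sections. It would follow from the section conjecture
together with height bounds of Szpiro type, since distinct points of small height
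cannot be congruent modulo many primes.
The results quoted above give no finite separating set of any size.
For rational points one can combine Frobenius traces with isogeny estimates
(cf. \cite{Faltings,Alpoge-Lawrence}), but a section is not known to carry either a
height or an abelian variety.

Call $(K,X,Q)$ an \emph{admissible triple} if $Q$ is a positive integer divisible by
every rational prime which divides $2g-2$, ramifies in $K$, or lies below a prime of
bad reduction of $X$. We prove the expected bound in the following stronger form.

\begin{thmA}[Theorem \ref{main}]
For every $g\geq2$ there are constants $c,\kappa$ with the following property.
Let $(K,X,Q)$ be an admissible triple of genus $g$, and let
\[
R\geq c\,[K:\bQ]\log Q .
\]
If two Selmer sections of $X$ have the same reduction at every prime $v\nmid Q$ of
degree one with $R<\fN(v)\leq R^\kappa$, then they are conjugate.
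\end{thmA}

The proof uses, as a black box, the existence of an absolute constant $\theta<1$ such
that no Dedekind zeta function has a zero of real part greater than $\theta$.
This is proved in the recent preprint \cite{Liu}, which extends \cite{OpenAI1}; see
Theorem \ref{liu}. Theorem A and its corollaries depend on that statement, and
Theorem B below does not.

\begin{corAone}[Corollary \ref{count}]
The number of conjugacy classes of Selmer sections of $X$ is at most
\[
\exp\bigl(c'([K:\bQ]\log Q)^{\kappa+2}\bigr),
\]
where $c'$ depends only on $g$.
\end{corAone}

By the $p$-adic section conjecture, proved in the preprint \cite{OpenAI2}, every
section is a Selmer section. With this further input, Theorem A and Corollary A.1
apply to all sections.

\begin{corAtwo}[Corollary \ref{points}]
Any two distinct points of $X(K)$ have different reductions at a prime $v\nmid Q$
with $\fN(v)\leq(c\,[K:\bQ]\log Q)^\kappa$.
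\end{corAtwo}

Theorem A rests on a statement about finite fields.
Write $\cX$ for the smooth projective model of $X$ over $\cO_K[1/Q]$.
Throughout, $N\geq2$ denotes a power of $2$.

\begin{thmB}[Theorem \ref{separation}]
To every admissible triple of genus $g$ one can attach a tower
$K\subset K_2\subset K_4\subset\cdots$ of fields unramified outside $Q$, with
$\mu_N\subset K_N$ and $[K_N:K]\leq N^{a}$ for some $a=a(g)$, such that the following
holds. For every integer $B\geq1$ there are $r,N_0$, depending only on $g$ and $B$,
such that, if $N\geq N_0$ and $w\nmid Q$ is a prime of $K_N$ of degree one with
$\fN(w)\leq N^B$, then the points of $\cX(\bF_w)$ are separated by the Frobenius
traces of the lisse $\bQ_2(\mu_N)$-sheaves of rank at most $r$ on
$\cX\otimes\cO_{K_N}[1/Q]$.
\end{thmB}

The essential point is that $B$ is arbitrary while $a$ is fixed.
Faltings' lemma determines a representation of $G_{K_N}$ of rank $r$ from the primes
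of norm at most $N^\beta$, and for large $N$ the exponent $\beta$ does not depend
on $r$. Thus, if two sections agree up to $N^\beta$, then Theorem B with $B=2\beta$
shows that they agree up to $N^{2\beta}$. We can then replace $N$ by $2N$ and repeat
the argument indefinitely.

The paper is arranged as follows.
In \S 2, we derive two consequences of the Rado--Horn theorem. Its use for
interpolation problems is taken from \cite{Nagel-Trok}.
In \S 3, we prove a rigidity statement for maps on a dense subset of $X(\bF_p)$ which
preserve power residue symbols (Proposition \ref{rigid}). It is an analogue in higher
genus of a theorem of Carlitz \cite{Carlitz}. The proof uses the Pl\"ucker formula
and Castelnuovo's method, and it is here that the residue field must be a prime field.

In \S 4, we compute the monodromy of a Kodaira--Parshin family twisted by a varying
character. Twisting by many characters is an idea of Lawrence and Sawin
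\cite{Lawrence-Sawin}. We use it to produce a large number of irreducible local
systems of bounded rank.
In \S 5, we show that their trace functions generate functions with very small
support, and we deduce Theorem B from \S 3.

In \S 6, we give the quantitative form of Faltings' lemma.
In \S 7, we prove Theorem A and its corollaries.

\section*{Notation}
\begin{itemize}[leftmargin=*]
\item
Unless stated otherwise, curves are smooth, projective and geometrically connected.
We write $J$ for the Jacobian of $X$, and $\Conf_k(X)\subset X^k$ for the space of
$k$-tuples of distinct points.

\item
For a finite prime $v$ of a number field, $\bF_v$ is the residue field and
$\fN(v)=\#\bF_v$. We say that $v$ has degree one if $\fN(v)$ is a prime number.
We write $G_F$ for the absolute Galois group of a field $F$, and $G(M/F)$ for the
group of a Galois extension.

\item
Conjugacy of sections means conjugacy under $\pi_1(X_{\overline K})$.
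We write $\Sel(X)$ for the set of conjugacy classes of Selmer sections.
For $s\in\Sel(X)$, the point $s_v\in X(K_v)$ inducing $s$ at $v$ is unique, and for
$v\nmid Q$ its reduction is $\red_v(s)\in\cX(\bF_v)$.
We use the same notation over finite extensions of $K$.

\item
We put $E_N=\bQ_2(\mu_N)$. Its residue field is $\bF_2$.
We fix an isomorphism $\overline{\bQ}_2\simeq\bC$ and an embedding
$\overline{\bQ}\subset\bC$.
\end{itemize}

\section{Consequences of the Rado--Horn theorem}

\begin{lem}\label{horn}
Let $k\geq1$ be an integer and $\Gamma$ a finite family of nonzero vectors in a
vector space. Assume that every subspace of dimension $\delta$ contains at most
$k\delta$ members of $\Gamma$. Then, for each $z\in\Gamma$, there is a product of
$2k$ linear forms which is nonzero at $z$ and vanishes at all members not
proportional to $z$.
\end{lem}
\begin{proof}
By the Rado--Horn theorem \cite{Horn}, the assumption implies that $\Gamma$ is a
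union of $k$ linearly independent families. Let $I$ be one of them, with any member
proportional to $z$ removed. Then $I$ is a union of two subsets whose spans do not
contain $z$. This is clear if $z$ is not in the span of $I$. Otherwise, take
$u\in I$ occurring in the expansion of $z$, and use $\{u\}$ and $I\setminus\{u\}$.
For each of the resulting $2k$ subsets, take a linear form vanishing on it but not
at $z$.
\end{proof}

\begin{lem}\label{sparse}
Let $P$ be a finite set, $k\geq1$ an integer, and $U$ a vector space of functions
from $P$ to a field, with $\dim U\geq 2\#P/k$.
Then there are at least $\#P/k^2$ nonzero functions, each a product of $2k$ elements
of $U$, whose supports are pairwise disjoint and have at most $k$ elements.
\end{lem}
\begin{proof}
Let $\mathrm{ev}_z\in U^*$ be evaluation at $z$.
Choose a subspace $W\subset U^*$ maximizing
\[
\#\{z\in P\mid \mathrm{ev}_z\in W\}-k\dim W .
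\]
The maximum is nonnegative, so $\dim W\leq\#P/k$.
As the $\mathrm{ev}_z$ span $U^*$, at least $\#P/k$ of them lie outside $W$.
By maximality, their images in $U^*/W$ satisfy the assumption of Lemma \ref{horn}.
In particular, they fall into at least $\#P/k^2$ classes of proportional vectors, each
of size at most $k$. A linear form on $U^*/W$ is an element of $U$ which vanishes at
every $z$ with $\mathrm{ev}_z\in W$. Hence Lemma \ref{horn} gives a function of the
required kind supported in each class.
\end{proof}

\begin{lem}\label{castelnuovo}
Let $k\geq1$ be an integer. Let $Y_1,Y_2\subset\bP^n$ be integral curves over an
algebraically closed field, possibly singular and possibly equal, each spanning
$\bP^n$ and of degree at most $kn$. Then the reduced curve $Y=Y_1\cup Y_2$ has at
most $8k^2n$ singular points.
\end{lem}
\begin{proof}
Let $H$ be the generic hyperplane, defined over the function field of the dual
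projective space. Geometrically, $\Gamma=H\cap Y$ consists of $\deg Y$ distinct
points. Each $\Gamma_i=H\cap Y_i$ spans $H$, and it is a single Galois orbit because
the incidence variety is irreducible.

Regard the points of $H$ as vectors in an $n$-dimensional space, and choose a basis
inside $\Gamma_i$. A subspace of dimension $\delta$ contains at most $\delta$ members
of each Galois conjugate of this basis. Averaging over the conjugates, we find that
it contains at most $\delta\,\#\Gamma_i/n\leq k\delta$ points of $\Gamma_i$.
By Lemma \ref{horn}, $\Gamma$ imposes independent conditions on forms of degree
$j\geq4k$. Hence the Hilbert function of $Y$ satisfies
$h_Y(j)-h_Y(j-1)\geq\deg Y$ for $j\geq4k$.
Since $h_Y(j)=j\deg Y+\chi(\cO_Y)$ for large $j$, we obtain
$\chi(\cO_Y)\geq1-(4k-1)\deg Y$.
Comparison with the normalization gives $\chi(\cO_Y)\leq2-\#\mathrm{Sing}(Y)$.
Therefore $\#\mathrm{Sing}(Y)\leq4k\deg Y\leq8k^2n$.
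\end{proof}

\section{Recovering points from power residue symbols}

In this section, $e\geq2$ is a power of $2$, $p\equiv1\bmod e$ is a prime number, and
$f=(p-1)/e$. We let $X$ be a curve of genus $g\geq2$ over $\bF_p$ such that
$J[e]\subset J(\bF_p)$.

\begin{definition}\label{symbol}
A \emph{cycle} is a formal $\bZ/e\bZ$-linear combination of points of $X(\bF_p)$.
It is \emph{principal} if it is congruent modulo $e$ to $\dv(h)$ for some
$h\in\bF_p(X)^*$. Let $D$ and $D'=\sum m_zz$ be principal cycles with disjoint
supports. Choose $h$ for $D$ without zeros or poles on the support of $D'$, and put
\[
\langle D,D'\rangle=\prod_z h(z)^{fm_z}\in\mu_e(\bF_p).
\]
We write $z\equiv z'$ if $z-z'$ is principal, that is, if $[z-z']\in eJ(\bF_p)$.
This relation has at most $e^{2g}$ classes.
\end{definition}

Given finitely many choices of $h$, we may represent $D'$ by a function whose divisor
is disjoint from all of their divisors. Weil reciprocity then shows that the symbol
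is symmetric and independent of $h$. It is multiplicative in each variable.

\begin{definition}\label{type}
Two tuples $(z_i)$ and $(z_i')$ in $\Conf_k(X)(\bF_p)$ have \emph{the same type} if
the map $\sum m_iz_i\mapsto\sum m_iz_i'$ identifies the principal cycles supported on
the two tuples and preserves their symbols.
\end{definition}

\begin{lem}\label{weil}
$(i)$ Let $A$ be a principal cycle supported on at most two points, and let $o\geq1$
be its order in the group of cycles. For $t\in X(\bF_p)$ outside the support of $A$,
the number of $z\equiv t$ with $\langle A,z-t\rangle=1$ is at most
$p/(oe^{2g})+O_{g,e}(\sqrt p)$.

\noindent
$(ii)$ Let $\Gamma\subset X\times X$ be an integral curve, possibly singular, which
is not the diagonal and is finite of degree at most $k$ over both factors.
The number of $(z,z')\in\Gamma(\bF_p)$ with $z\equiv z'$ is at most
$2\sqrt{gk}\,p/e+O_{g,k,e}(\sqrt p)$.
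\end{lem}
\begin{proof}
$(i)$: Choose $h$ for $A$ with $h(t)=1$. Consider the $J[e]\times\mu_e$-cover of $X$
defined by $eP=[z-t]$ and $u^e=h(z)$. The first equation defines a geometrically
connected \'etale cover, and the second has a point of ramification index $o$.
Hence there are at most $e/o$ geometric components, all of bounded genus.
Each point to be counted has $e^{2g+1}$ rational preimages. Apply the Weil bound.

$(ii)$: The arithmetic genus of $\Gamma$ is $O_{g,k}(1)$ by the Hodge index theorem.
We may therefore assume that $\Gamma$ is geometrically integral and replace it by its
normalization. The map $\delta\colon\Gamma\to J$, $(z,z')\mapsto[z-z']$, is
nonconstant because $g\geq2$. For the theta divisor $\Theta$, the parallelogram law
gives $\deg\delta^*\Theta\leq4gk$.
If $\delta_*\colon\Jac(\Gamma)\to J$ kills the $2^j$-torsion, then it is divisible by
$2^j$, so that $4^j\leq4gk$. Thus $\delta_*(\Jac(\Gamma)[e])$ has order at least
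$e/(2\sqrt{gk})$. This group is the geometric monodromy group of the pull-back of
$[e]\colon J\to J$ to $\Gamma$, which therefore has at most $2\sqrt{gk}\,e^{2g-1}$
geometric components. Each point to be counted has $e^{2g}$ rational preimages, and we
conclude as before.
\end{proof}

\begin{prop}\label{rigid}
Let $g\geq2$ and $b\geq1$ be integers, and let $c>0$. There exist a power $e$ of $2$
and integers $k,p_0$ with the following property.
Let $p\geq p_0$ and $X$ be as above, $x,y\in X(\bF_p)$, and
$Z\subset X(\bF_p)\setminus\{x\}$ with $\#Z\geq cp$.
Let $C_z\subset X(\bF_p)$ for $z\in Z$. Assume that the following conditions hold:
\begin{itemize}
\item[(a)] The sets $C_z$ are pairwise disjoint, $\#C_z\leq b$, and $z'\equiv z$ for
all $z'\in C_z$.
\item[(b)] For all $j\leq k$ and all distinct $z_1,\dots,z_j\in Z$, there are
$z_i'\in C_{z_i}$ such that $(x,z_1,\dots,z_j)$ and $(y,z_1',\dots,z_j')$ have the
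same type.
\end{itemize}
Then $x=y$.
\end{prop}
\begin{proof}
We take $e$ large in terms of $g,b,c$, put
\[
d=8g,\qquad k_0=e^{2g}+2,\qquad k_1=e^{2g}+2d+2,\qquad k=k_0+b^{k_0}k_1,
\]
and then take $p_0$ large. Implied constants may depend on $g,b,c,e$, except that
those in $O_g$ depend only on $g$.

\medskip\noindent
\emph{Step 1. There are $Z_1\subset Z$ with $\#Z_1\geq cp/3$ and points
$\iota z\in C_z$ for $z\in Z_1$, such that $(x,z_1,\dots,z_j)$ and
$(y,\iota z_1,\dots,\iota z_j)$ have the same type for all $j\leq k_1$ and all
distinct $z_i\in Z_1$.}

There are at least $c^2p^2/(2e^{2g})$ pairs $(a_1,a_2)$ of distinct points of $Z$ with
$a_1\equiv a_2$. Call such a pair \emph{bad for} $z\in Z$ if $z\in\{a_1,a_2\}$, or if
\[
\langle a_1'-a_2',z'-z''\rangle=1
\]
for some $a_i'\in C_{a_i}$ and some distinct $z',z''\in C_z$.
The cycle $z'-z''$ has order $e$, and $(a_1',a_2')$ determines $(a_1,a_2)$.
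Hence, by Lemma \ref{weil} $(i)$, at most $3b^2p^2/e^{2g+1}$ pairs are bad for a
given $z$. If $e\geq12b^2/c^2$, we can therefore fix a pair $(a_1,a_2)$ which is bad
for at most half of the points of $Z$.

Let $\mathbf a$ be the tuple consisting of $a_1$, $a_2$ and one point of
$Z\setminus\{a_1,a_2\}$ from each class which meets this set. Its length is at most
$k_0$. Let $Z_1$ be the set of $z\in Z$ which do not occur in $\mathbf a$ and for
which $(a_1,a_2)$ is not bad.

There is $\mathbf a'\in\prod_{a\in\mathbf a}C_a$ such that, for every tuple
$\mathbf z$ of at most $k_1$ distinct points of $Z_1$, the tuple
$(x,\mathbf a,\mathbf z)$ has the same type as some $(y,\mathbf a',\mathbf z')$ with
$z_i'\in C_{z_i}$. Otherwise, we choose a counterexample $\mathbf z$ for each of the
at most $b^{k_0}$ candidates $\mathbf a'$, and (b) fails for the union of $\mathbf a$
and these counterexamples.

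For $z\in Z_1$, let $t\equiv z$ be the chosen representative in $\mathbf a$.
Any partner $z'\in C_z$ of $z$ in such a tuple satisfies
$\langle a_1'-a_2',z'-t'\rangle=\langle a_1-a_2,z-t\rangle$.
Since $(a_1,a_2)$ is not bad for $z$, this determines $z'$, and we put $\iota z=z'$.
Note that $\iota$ is injective and $\iota z\equiv z$.

\medskip\noindent
\emph{Step 2. Construction of a large linear system.}

For a subset $T\subset Z_1$ with $d$ elements, put $D_T=\sum_{t\in T}t$ and
$D_T'=\sum_{t\in T}\iota t$. The pair of divisor classes $([D_T],[D_T'])$ takes
$O(p^{2g})$ values, so one value is taken by $\gg p^{d-2g}$ subsets.
Fix one of them, $T_0$. For each such $T$, choose functions with
\[
\dv(\varphi_T)=D_T-D_{T_0},\qquad \dv(\varphi_T')=D_T'-D_{T_0}'.
\]
By Step 1, we have
$\langle D_T-D_{T_0},z-t\rangle=\langle D_T'-D_{T_0}',\iota z-\iota t\rangle$
for $z\equiv t$ in $Z_1\setminus(T\cup T_0)$. That is,
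$\varphi_T(z)^f/\varphi_T'(\iota z)^f\in\mu_e$ depends only on the class of $z$.
There are $O(1)$ maps from the set of classes to $\mu_e$. Hence there are a family
$\cT$ of $\gg p^{d-2g}$ subsets and a map $\lambda\colon Z_1\to\mu_e$ such that
\begin{equation}\label{match}
\varphi_T(z)^f=\lambda(z)\,\varphi_T'(\iota z)^f
\qquad(T\in\cT,\ z\in Z_1\setminus T_0).
\end{equation}
Here both sides vanish if $z\in T$.
The number $\nu$ of points in $\bigcup_{T\in\cT}T\setminus T_0$ satisfies
$\nu\gg p^{1-2g/d}=p^{3/4}$.

For $j=0,1,2$, let $W_j\subset H^0(X,\cO(jfD_{T_0}))$ be the span of the products of
$j$ functions $\varphi_T^f$ with $T\in\cT$, and put $n_j=\dim W_j$.
We claim that $n_2>f/2$. Suppose not, so that $n_1\leq n_2\leq f/2$.
If $e>2d$, the linear system $W_j$ has degree $jdf<p$. It is therefore classical
(\cite[\S 1]{Stohr-Voloch}), and its vanishing orders $v_0(z)<v_1(z)<\cdots$ satisfy
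the Pl\"ucker inequality
\[
\sum_z\sum_{i=0}^{n_j-1}(v_i(z)-i)\leq n_jjdf+n_j(n_j-1)(g-1)\leq(2d+g)fn_j .
\]
If $j\geq1$ and $z\in T\setminus T_0$, then the subspace $\varphi_T^fW_{j-1}$ of
$W_j$ vanishes to order at least $f$ at $z$. Thus $z$ contributes at least
$n_{j-1}f/2$ to the left side, and $n_j\gg\nu n_{j-1}$.
It follows that $n_2\gg\nu^2\gg p^{3/2}$, which is absurd. This proves the claim.

\medskip\noindent
\emph{Step 3. The set $Z_2=\{z\in Z_1\mid\iota z=z\}$ has at least $cp/4$ elements.}

Let $W$ be the span of the pairs
$((\varphi_T\varphi_{T'})^f,(\varphi_T'\varphi_{T'}')^f)$ with $T,T'\in\cT$.
By (\ref{match}), each $(F,F')\in W$ satisfies $F(z)=\lambda(z)^2F'(\iota z)$ on
$Z_1\setminus T_0$. For large $e$, this set has more than $2df$ elements, so that
$F=0$ if and only if $F'=0$. Hence $\dim W=n_2$.
Put $n=n_2-1$. A basis of $W$ defines two morphisms $\psi,\psi'\colon X\to\bP^n$ whose
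images $Y,Y'$ span $\bP^n$, and $\psi(z)=\psi'(\iota z)$ for all but at most $2d$
points $z\in Z_1$.

We have $n\leq\deg Y$ and $\deg\psi\cdot\deg Y\leq2df\leq5dn$, and similarly for
$\psi'$. In particular, $\psi$ and $\psi'$ have degree at most $5d$ onto their images.
By Lemma \ref{castelnuovo}, $Y\cup Y'$ has $O_g(p/e)$ singular points.
Thus, for all but $O_g(p/e)$ points $z\in Z_1$, the point $\psi(z)=\psi'(\iota z)$ is
a smooth point of $Y\cup Y'$. For large $e$ such points exist, so $Y=Y'$.
For these $z$, the pair $(z,\iota z)$ lies on the fiber product of $\psi$ and $\psi'$
over the normalization of $Y$. This fiber product is finite and flat of degree at most
$5d$ over both factors. Since $\iota z\equiv z$, Lemma \ref{weil} $(ii)$ shows that
its components other than the diagonal contain only $O_g(p/e)+O(\sqrt p)$ of the
pairs. The assertion follows for large $e$.

\medskip\noindent
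\emph{Step 4. Conclusion.}

Let $m$ be the index in $\Pic(X)/e\Pic(X)$ of the subgroup generated by $Z_2$.
Then $Z_2$ meets at most $e^{2g}/m$ classes. By Lemma \ref{weil} $(i)$ with $A=0$, we
have $\#Z_2\leq p/m+O(\sqrt p)$, so $m\leq8/c$.
There is a cycle $D$, supported on at most $e^{2g}$ points of $Z_2$, such that $mx+D$
is principal. By Step 1, $my+D$ is also principal, and
\[
\langle m(x-y),z-t\rangle
=\langle mx+D,z-t\rangle\,\langle my+D,z-t\rangle^{-1}=1
\]
for all $z\equiv t$ in $Z_2$ outside the support of $D$.
If $x\neq y$, then $m(x-y)$ has order at least $e/m$. Applying Lemma \ref{weil} $(i)$
to each class, we obtain
\[
cp/4\leq\#Z_2\leq mp/e+O(\sqrt p),
\]
which is false for $e>64/c^2$ and large $p$.
\end{proof}

\section{The monodromy of twisted Kodaira--Parshin families}

This section is topological. Let $\Sigma\to\Sigma_0$ be a connected unramified double
cover of a closed oriented surface of genus $g\geq2$, with involution $\tau$. Put
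\[
n=4g-2,\qquad \mathbb T=\Hom(H_1(\Sigma,\bZ),\bC^*)\simeq(\bC^*)^n,\qquad
U_x=\Sigma\setminus\{x,\tau x\}.
\]
The pairs $(x,\eta)$, where $\eta\in H^1(U_x,\pm1)$ is nontrivial around both
punctures, form a cover of $\Sigma$ of degree $2^n$. Let $\Sigma'$ be a connected
component, with base point $(x,\eta)$. For given $g$, these data have finitely many
topological types.

For $\chi\in\mathbb T$, the space
$V_\chi=H^1(U_x,\eta\chi)=H^1_c(U_x,\eta\chi)$ has dimension $n$, and the other
cohomology groups vanish. A diffeomorphism preserving the class $\eta\chi$ lifts to
the local system uniquely up to a scalar. We thus obtain a representation
$\pi_1(\Sigma')\to\PGL(V_\chi)$. Let $A_\chi$ be the resulting representation on
$\mathfrak{sl}(V_\chi)$. The $V_\chi$ are the fibers of an algebraic vector bundle on
$\mathbb T$, and the $A_\chi$ form an algebraic family of representations.

Fix an even integer $m>0$, depending only on $g$, such that the $m$-th power of every
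loop in $\Sigma$ lifts to a loop in $\Sigma'$.
Call a simple loop $\gamma$ based at $x$ or $\tau x$ \emph{good} if
$\gamma\cap\tau\gamma=\emptyset$.

\begin{lem}\label{push}
Let $\gamma$ be a good loop. There is an element of $\pi_1(\Sigma')$ which, whenever
$\chi(\gamma),\chi(\tau\gamma)\neq\pm1$, acts on $V_\chi$ up to a scalar as
\[
1+(\chi(\gamma)^m-1)\varepsilon_\gamma+(\chi(\tau\gamma)^m-1)\varepsilon_{\tau\gamma},
\]
where $\varepsilon_\gamma,\varepsilon_{\tau\gamma}$ are orthogonal idempotents of rank
one.
\end{lem}
\begin{proof}
Let $P\subset U_x$ be a thin annulus around $\gamma$ with the puncture removed.
The local system has monodromy $\pm\chi(\gamma)\neq1$ on the two boundary circles of
$P$, so it has no cohomology there. The same holds for $\tau P$.
By the Mayer--Vietoris sequence, $V_\chi$ is the direct sum of the lines
$H^1(P,\eta\chi)$, $H^1(\tau P,\eta\chi)$ and the cohomology of the complement.
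Let $\varepsilon_\gamma,\varepsilon_{\tau\gamma}$ be the projections onto the lines.

Push the two punctures $m$ times along $\gamma$ and $\tau\gamma$. The resulting
diffeomorphism is the identity outside $P\cup\tau P$. On $P$, it is isotopic to the
identity through an isotopy which turns both boundary circles $m$ times in the same
direction. Parallel transport along this isotopy gives a lift to the local system on
$P$ which acts trivially on $H^1(P,\eta\chi)$. As $m$ is even, this lift acts by the
same scalar $\chi(\gamma)^{\pm m}$ over both boundary circles. Divide it by that
scalar, do the same on $\tau P$, and extend by the identity. We obtain the displayed
operator or its inverse.
\end{proof}

\begin{lem}\label{generic}
If the coordinates of $\chi$ are algebraically independent over $\bQ$, then the image
of $\pi_1(\Sigma')$ is Zariski dense in $\PGL(V_\chi)$.
\end{lem}
\begin{proof}
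Identify $V=V_\chi$ with locally finite homology. A good loop $\gamma$, regarded as an
open arc in $U_x$, gives a class $v_\gamma\in V$. Using the dual local system and the
intersection pairing, it also gives $f_\gamma\in V^*$.
Both are supported in the set $P$ above. Thus $\varepsilon_\gamma$ is a multiple of
$v_\gamma\otimes f_\gamma$, provided that $[\gamma]$, $v_\gamma$ and $f_\gamma$ are
nonzero.

The local monodromy at a puncture is $-1$. Hence $v_\gamma$ is represented by a
compact cycle, in which each end of the arc is replaced by $\pm\frac12$ times a small
circle. Consequently, $f_{\gamma'}(v_\gamma)$ is a sum of terms $\pm\chi(u)$, one for
each crossing in $U_x$, and terms $\pm\frac12\chi(u)$, one for each pair of ends at a
common puncture, with various $u\in H_1(\Sigma,\bZ)$. We regard it as a Laurent
polynomial in $\chi$. It is nonzero in each of the following cases.
\begin{itemize}
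\item[(1)] $\gamma,\gamma'$ have nonzero homology classes and meet only at their
common base point. Then $2f_{\gamma'}(v_\gamma)$ is congruent modulo $2$ to a monomial
times $(1+\chi(\gamma))(1+\chi(\gamma'))$.
\item[(2)] $\gamma,\gamma'$ have different base points and odd intersection number.
Then $f_{\gamma'}(v_\gamma)$ takes an odd value at $\chi=1$.
\end{itemize}

Choose standard simple loops $a_1,b_1,\dots,a_g,b_g$ on $\Sigma_0$, meeting only at
the image of $x$, such that only $b_1$ does not lift to a loop.
The others lift to $n$ good loops, half of them based at $x$ and half at $\tau x$.
The two halves are disjoint. The complement of these loops consists of two open annuli
whose cores project to $\pm[a_1]$. The local system is nontrivial on both annuli, so
their locally finite homology vanishes. Hence the $n$ vectors $v_\gamma$ form a basis
of $V$, and the $f_\gamma$ form a basis of $V^*$.

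We need one more loop. Take an isotopy of $\Sigma_0$ which drags the base point around
$b_1$, lift it to $\Sigma$, and apply it to the lift of $b_2$ at $x$. This gives a good
loop $\gamma_0$ based at $\tau x$. It has odd intersection number with the lift
$\alpha_2$ of $a_2$ at $x$.

Let $\fg$ be the Lie algebra of the preimage in $\GL(V)$ of the Zariski closure of the
monodromy. Suppose that $\gamma$ is $\gamma_0$ or a lift of $a_i$ or $b_i$ with
$i\geq2$. Intersection numbers show that $[\gamma]$ and $[\tau\gamma]$ are linearly
independent, so $\varepsilon_\gamma\in\fg$ by Lemma \ref{push}.
For the lift $\alpha_1$ of $a_1$ at $x$, we have $[\alpha_1]=[\tau\alpha_1]\neq0$, so
$\varepsilon=\varepsilon_{\alpha_1}+\varepsilon_{\tau\alpha_1}\in\fg$.
By (1), $\varepsilon\varepsilon_{\alpha_2}\varepsilon$ is a nonzero multiple of
$\varepsilon_{\alpha_1}$. Thus the associative algebra generated by $\fg$ contains
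$v_\gamma\otimes f_\gamma$ for all $n+1$ loops.
A nonzero $\fg$-stable subspace therefore contains some $v_\gamma$, and then all of
them by (1) and (2). Hence $\fg$ acts irreducibly.

An irreducible Lie algebra containing an idempotent of rank one is $\mathfrak{gl}(V)$.
Indeed, let $L$ and $L'$ be the image and the kernel of the idempotent. They induce a
grading of $\fg$ with $\fg_{-1}\subset\Hom(L,L')$ and $\fg_1\subset\Hom(L',L)$.
The subspace $L+\fg_{-1}L$ is $\fg$-stable, so $\fg_{-1}=\Hom(L,L')$.
Dually, $\fg_1=\Hom(L',L)$, and these two spaces generate $\mathfrak{sl}(V)$.
\end{proof}

\begin{prop}\label{many}
For all $N$ large in terms of $g$, there is a set $\Xi\subset\mathbb T[N]$ with
$\#\Xi\gg_gN$ such that the representations $\bigotimes_{\chi\in I}A_\chi$, for
$I\subset\Xi$, are irreducible and pairwise non-isomorphic.
\end{prop}
\begin{proof}
Irreducibility is a Zariski open condition. By Lemma \ref{generic}, the $\chi$ with
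$A_\chi$ reducible lie on a fixed hypersurface, which contains $O_g(N^{n-1})$ points of
$\mathbb T[N]$. Suppose that $A_\chi$ is irreducible. The Lie algebra of the Zariski
closure of the monodromy is a subrepresentation, so this closure is either
$\PGL(V_\chi)$ or finite. In the second case its order is $O_g(1)$. Indeed, by Jordan's
theorem its preimage in $\SL(V_\chi)$ has an abelian normal subgroup of bounded index.
This subgroup is scalar, since otherwise the traceless combinations of the projections
onto its eigenspaces would form a proper nonzero subrepresentation of $A_\chi$.

Let $\gamma$ be the loop $\alpha_2$ above. Its homology class is primitive, as is that
of $\tau\gamma$. By Lemma \ref{push}, for all but $O_g(N^{n-1})$ points
$\chi\in\mathbb T[N]$, a fixed element of $\pi_1(\Sigma')$ has $\chi(\gamma)^m$ as an
eigenvalue on $A_\chi$. It follows that the monodromy is Zariski dense for all but
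$O_g(N^{n-1})$ points. It also follows that each isomorphism class of $A_\chi$ occurs
for $O_g(N^{n-1})$ points. We can therefore choose $\gg_gN$ characters with dense
monodromy and pairwise non-isomorphic $A_\chi$. Let $\Xi$ be this set.

Every automorphism of $\PGL_n$ preserves the class of the adjoint representation.
By the lemmas of Goursat and Ribet (cf. \cite[\S 1.8]{Katz2}), the image of
$\pi_1(\Sigma')$ is Zariski dense in $\prod_{\chi\in\Xi}\PGL(V_\chi)$.
The assertion follows.
\end{proof}

\section{Separating points by Frobenius traces}

Let $(K,X,Q)$ be an admissible triple of genus $g$. We first construct the tower
$(K_N)$. There is an extension $K'/K$ of degree $O_g(1)$, unramified outside $Q$, such
that the following objects exist over $\cO_{K'}[1/Q]$. In each case it suffices to
split a finite \'etale scheme of bounded degree.
\begin{itemize}
\item A class $\xi\in\Pic^1_{\cX}$ such that $(2g-2)\xi$ is the canonical class.
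\item A geometrically connected \'etale double cover $\cC\to\cX$, with involution
$\tau$. It is obtained as a quotient of the pull-back of $[2]$ along
$z\mapsto[z]-\xi$.
\item A geometrically connected component $\cC'$ of the finite \'etale $\cC$-scheme of
those classes in $R^1q_*\mu_2$ which are ramified at both punctures. Here $q$ is the
family over $\cC$ with fibers $\cC\setminus\{x,\tau x\}$.
\end{itemize}
Let $\eta$ be the tautological class over $\cC'$. Let $\mathbf J$ be the product of $J$
and the Jacobian of the generic fiber of $\cC$, and put
\[
K_N=K'(\mathbf J[N]),\qquad \cO_N=\cO_{K_N}[1/Q].
\]
Then $K_N$ contains $\mu_N$ and is unramified outside $Q$, and $[K_N:K]\leq N^a$ for an
integer $a$ depending only on $g$. We identify $\mu_N(K_N)$ with $\mu_N(E_N)$, so that
a $\mu_N$-torsor on an $\cO_N$-scheme gives a lisse $E_N$-sheaf of rank one.

In the rest of this section, all schemes are taken over $\cO_N$. We fix an integer
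$B\geq1$ and a prime $w\nmid Q$ of $K_N$ of degree one with $p=\fN(w)\leq N^B$.
Note that $p\equiv1\bmod N$, so $p>N$. Implied constants depend only on $g$ and $B$
unless indicated, and $N$ is large in terms of $g$ and $B$.

\begin{definition}
Let $\cY$ be a smooth $\cO_N$-scheme. A function $\cY(\bF_w)\to E_N$ has
\emph{level at most $r$} if it is an $E_N$-linear combination, of any length, of
Frobenius trace functions of lisse $E_N$-sheaves of rank at most $r$ on $\cY$.
\end{definition}

We stress that the sheaves must be lisse on all of $\cY$, and not only on its fiber
at $w$.

\begin{lem}\label{operations}
Pull-backs and linear combinations do not increase the level, and the level of a
product is at most the product of the levels. Summation over the rational points of the
fibers of a finite \'etale map of degree $k$, or of a projection
$\Conf_{k+1}(\cX)\to\Conf_k(\cX)$, multiplies the level by $O_{g,k}(1)$.
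\end{lem}
\begin{proof}
Only the projection $\pi$ needs comment. It is the complement of $k$ disjoint sections
in a smooth proper curve, over a regular base of generic characteristic zero.
By Abhyankar's lemma, every lisse sheaf $\mathcal F$ is tame along these sections.
Hence the $R^i\pi_!\mathcal F$ are lisse (\cite[4.7.1]{Katz1}), of rank at most
$(2g+k)\operatorname{rank}\mathcal F$. Apply the Grothendieck trace formula.
\end{proof}

\begin{prop}\label{bumps}
There are $\gg p$ nonzero functions $\cX(\bF_w)\to\bZ_{\geq0}$ of level $O(1)$ whose
supports are pairwise disjoint and have $O(1)$ elements.
\end{prop}
\begin{proof}
Apply \S 4 to the complex points of $\cC'\to\cC\to\cX$. By the choice of $K_N$, each
$\chi\in\mathbb T[N]$ gives a section $\eta\chi$ of $R^1q_*\mu_N$ over $\cC'$.
\'Etale locally on $\cC'$, it is the class of a $\mu_N$-torsor. For the associated
sheaf $\mathcal L$ of rank one, $R^1q_!\mathcal L$ is lisse of rank $4g-2$. It is pure
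of weight one, because $\mathcal L$ is ramified at both punctures.
Two choices of the torsor are locally isomorphic, uniquely up to a scalar.
Therefore the sheaves of traceless endomorphisms of $R^1q_!\mathcal L$ glue to a lisse
sheaf $\cA_\chi$ on $\cC'$. It is pure of weight zero, and its complex fiber is
$A_\chi$.

Let $\Xi$ be as in Proposition \ref{many}. Since $\#\Xi\gg N$ and $p\leq N^B$, we can
choose $p$ distinct subsets $I\subset\Xi$ with $B+1$ elements. The sheaves
$\bigotimes_{\chi\in I}\cA_\chi$ have rank $O(1)$. As the specialization map of
fundamental groups is surjective, they are geometrically irreducible and pairwise
non-isomorphic on the fiber at $w$. Let $t_I$ be their trace functions.
By Deligne's theorem \cite{Deligne}, the Gram matrix $G$ of these functions satisfies
\[
G_{I,I'}=\sum_{x\in\cC'(\bF_w)}t_I(x)\overline{t_{I'}(x)}=p\,\delta_{I,I'}+O(\sqrt p).
\]
Thus $\tr G\gg p^2$ and $\tr G^2\ll p^3$. By the Cauchy--Schwarz inequality, $G$ has
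rank at least $(\tr G)^2/\tr G^2\gg p$. Hence the $t_I$ span a space of dimension
$\gg p$, whereas $\#\cC'(\bF_w)\ll p$.

Lemma \ref{sparse} now gives $\gg p$ nonzero functions on $\cC'(\bF_w)$ of level
$O(1)$, with disjoint supports of size $O(1)$. Each takes $O(1)$ values, so the
characteristic function of its support is a polynomial in it of degree $O(1)$.
Sum these characteristic functions over the fibers of $\cC'\to\cX$. The support of each
resulting function meets $O(1)$ of the other supports, so we can select $\gg p$ of them
with disjoint supports.
\end{proof}

For $e$ dividing $N$, the fiber of $\cX$ at $w$ satisfies the assumptions of \S 3.
We identify $\mu_e(\bF_w)$ with $\mu_e(E_N)$.

\begin{lem}\label{types}
Let $e\geq2$ divide $N$. The characteristic function of each class for $\equiv$ on
$\cX(\bF_w)$ has level at most $1$. The characteristic function of each type on
$\Conf_k(\cX)(\bF_w)$ has level $O_{g,e,k}(1)$.
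\end{lem}
\begin{proof}
The pull-back of $[e]$ along $z\mapsto[z]-\xi$ is a torsor under the constant group
$J[e]$. Its characters give sheaves of rank one, whose trace functions are all the
characters of $J(\bF_w)/eJ(\bF_w)$ evaluated at $[z]-\xi$. This proves the first
assertion.

Let $\mathbf m,\mathbf m'\in(\bZ/e\bZ)^k$ have disjoint supports, and let each have sum
zero. For $\mathbf t\in\Conf_k(\cX)(\bF_w)$, put $D=\sum m_it_i$ and $D'=\sum m_i't_i$.
Define $\Lambda_{\mathbf m,\mathbf m'}(\mathbf t)$ to be $\langle D,D'\rangle$ if both
cycles are principal, and $0$ otherwise. These $O_{e,k}(1)$ functions take at most
$e+1$ values each, and their joint level sets are the types. It therefore suffices to
show that each has level at most $e^{2g}$.

Let $\cY\to\Conf_k(\cX)$ be the finite \'etale scheme of degree $e^{2g}$ whose
geometric fiber at $\mathbf t$ consists of the classes in
$H^1(X\setminus\{t_i\mid m_i\neq0\},\mu_e)$ with residue $m_i$ at $t_i$.
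\'Etale locally on $\cY$, represent the tautological class by a torsor $\mathcal P$.
Since $\sum m_i'=0$, the $\mu_e$-torsor $\bigotimes_i(t_i^*\mathcal P)^{\otimes m_i'}$
is canonically independent of this choice. It defines a sheaf of rank one on $\cY$.

By Kummer theory, the $\bF_w$-points of $\cY$ above $\mathbf t$ are the functions $h$
with $\dv(h)\equiv D\bmod e$, modulo constants and $e$-th powers. After dualizing the
sheaf if necessary, its trace at $h$ is $\prod_ih(t_i)^{m_i'(p-1)/e}$.
Such points exist if and only if $D$ is principal, and then they form a torsor under
$J[e]$. The Tate pairing $J[e]\times J(\bF_w)/eJ(\bF_w)\to\mu_e$ is perfect
(\cite{Frey-Ruck}). Hence the sum of the traces over these points vanishes unless $D'$
is principal. In all cases it equals $e^{2g}\Lambda_{\mathbf m,\mathbf m'}(\mathbf t)$.
\end{proof}

\begin{theorem}\label{separation}
There are $r$ and $N_0$, depending only on $g$ and $B$, such that the following holds.
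If $N\geq N_0$ and $w\nmid Q$ is a prime of $K_N$ of degree one with $\fN(w)\leq N^B$,
then the functions of level at most $r$ separate the points of $\cX(\bF_w)$.
\end{theorem}
\begin{proof}
Let $x,y\in\cX(\bF_w)$. Take the functions of Proposition \ref{bumps}, discard any one
whose support contains $x$, and choose a point in each remaining support.
This gives a set $Z$ with $\#Z\geq cp$ and functions $u_z$, for $z\in Z$, with supports
of size at most $b$. Here $b$ and $c>0$ depend only on $g$ and $B$.
Let $e,k,p_0$ be given by Proposition \ref{rigid}, and require $N_0\geq\max(e,p_0)$.
Multiply $u_z$ by the characteristic function of the class of $z$, and let $C_z$ be its
new support. Then $z\in C_z$, and condition (a) of Proposition \ref{rigid} holds.

Let $z_1,\dots,z_j\in Z$ be distinct, with $j\leq k$. Let $\Phi$ be the characteristic
function of the type of $(x,z_1,\dots,z_j)$. By Lemmas \ref{operations} and
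\ref{types}, the function
\[
F(t_0)=\sum_{t_1,\dots,t_j}\Phi(t_0,t_1,\dots,t_j)\,u_{z_1}(t_1)\cdots u_{z_j}(t_j),
\]
where the sum is over the fiber of $\Conf_{j+1}(\cX)(\bF_w)$ above $t_0$, has level at
most some $r$ depending only on $g$ and $B$. All terms are nonnegative integers, and
$F(x)>0$. If no function of level at most $r$ separates $x$ and $y$, then $F(y)>0$.
This is condition (b) of Proposition \ref{rigid}, and hence $x=y$.
\end{proof}

\section{A quantitative form of Faltings' lemma}

We use the following result without proof.

\begin{theorem}[{\cite[Corollary 19.2]{Liu}}]\label{liu}
There is an absolute constant $\theta<1$ such that, for every number field $M$, the
Dedekind zeta function $\zeta_M(s)$ has no zero with $\operatorname{Re}s>\theta$.
\end{theorem}

\begin{lem}\label{chebotarev}
There is an absolute integer $A\geq1$ with the following property.
Let $Q\geq2$, and let $M$ be a number field of degree $n$ over $\bQ$ which is
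unramified outside $Q$. Let $M/F$ be Galois and $\sigma\in G(M/F)$.
Then $\sigma$ is a Frobenius element at a prime $w\nmid Q$ of $F$ of degree one with
$\fN(w)\leq(2n\log Q)^A$.
\end{lem}
\begin{proof}
This is the usual argument. We may replace $F$ by the fixed field of $\sigma$, since a
prime of degree one of that field lies above one of $F$ with the same Frobenius
element. Then $\zeta_M$ is the product of the Hecke $L$-functions $L(s,\chi)$ of the
characters of $\langle\sigma\rangle$. These are holomorphic away from $s=1$ and do not
vanish at $s=1$. Hence they have no zero with $\operatorname{Re}s>\theta$, where
$\theta\geq1/2$.

Hensel's bound for the different gives $\log|\mathrm{disc}\,M|\ll n^2\log Q$.
Put $\theta_1=(1+\theta)/2$. The conductor-discriminant formula and the partial
fraction expansion of $L'/L$ (\cite[\S 5]{Lagarias-Odlyzko}) give
\[
\frac{L'}{L}(\theta_1+it,\chi)\ll n^2\log Q\cdot\log(|t|+2).
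\]
Fix a smooth function $\phi\geq0$ of integral $1$ supported in $[1/2,1]$.
Apply Mellin inversion, shift the contour to $\operatorname{Re}s=\theta_1$, and use the
orthogonality of characters. We obtain
\[
\sum_w\phi(\fN(w)/x)\log\fN(w)=\frac{x}{[M:F]}+O(x^{\theta_1}n^2\log Q),
\]
where $w\nmid Q$ runs over the primes of degree one with Frobenius element $\sigma$.
Here we have removed the powers of primes dividing $Q$, which contribute $O(n\log Q)$,
and the prime powers whose norm is not prime, which contribute $O(n\sqrt x)$.
The right side is positive for $x=(2n\log Q)^A$ if $A$ is large.
\end{proof}

\begin{lem}[{cf. \cite[proof of Satz 5]{Faltings}}]\label{faltings}
Let $F$ be a number field unramified outside $Q\geq2$. Let
$\rho,\rho'\colon G_F\to\GL_r(E_N)$ be continuous and unramified outside $Q$.
Assume that their Frobenius traces agree at all primes $w\nmid Q$ of degree one with
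\[
\fN(w)\leq\bigl(2^{2r^2+1}[F:\bQ]\log Q\bigr)^A .
\]
Then $\tr\rho=\tr\rho'$.
\end{lem}
\begin{proof}
Let $\mathfrak A$ be the $\cO_{E_N}$-algebra spanned by the image of
$\rho\oplus\rho'$. It is a free module of rank at most $2r^2$. Let $\varpi$ be a
uniformizer of $E_N$. Since the residue field is $\bF_2$, the image of $G_F$ in
$(\mathfrak A/\varpi\mathfrak A)^*$ has order at most $2^{2r^2}$.
By Lemma \ref{chebotarev}, each element of this image is the image of a Frobenius
element at one of the given primes. By Nakayama's lemma, these Frobenius elements span
$\mathfrak A$. The linear form $\tr\rho-\tr\rho'$ vanishes on them, and so it is zero.
\end{proof}

\section{The main results}

Let $(K,X,Q)$ be an admissible triple of genus $g$, and let $(K_N)$ and $a$ be as in
\S 5. Put
\[
\beta=(a+2)A .
\]
Let $r$ and $N_0$ be given by Theorem \ref{separation} for $B=2\beta$, and put
\[
N_1=\max\bigl(N_0,\ 2^{2r^2+1},\ [K:\bQ]\log Q\bigr).
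\]
The numbers $\beta$, $r$ and $N_0$ depend only on $g$.
For $s,s'\in\Sel(X)$, consider the condition
\begin{itemize}
\item[$(\ast_N)$] $\red_w(s)=\red_w(s')$ for every prime $w\nmid Q$ of $K_N$ of degree
one with $\fN(w)\leq N^\beta$.
\end{itemize}

\begin{prop}\label{propagate}
If $N\geq N_1$, then $(\ast_N)$ implies $(\ast_{2N})$.
\end{prop}
\begin{proof}
Let $\mathcal F$ be a lisse $E_N$-sheaf of rank at most $r$ on $\cX_{\cO_N}$.
Composing its monodromy representation with $s$ and $s'$, we obtain representations
$\rho,\rho'$ of $G_{K_N}$. For $w\nmid Q$, the local point $s_w$ extends to an integral
point of $\cX$. Hence $\rho$ is unramified at $w$, and its Frobenius trace is that of
$\mathcal F$ at $\red_w(s)$. The same holds for $\rho'$. Since
\[
2^{2r^2+1}[K_N:\bQ]\log Q\leq N^{a+2},
\]
condition $(\ast_N)$ and Lemma \ref{faltings} give $\tr\rho=\tr\rho'$.

Thus, for every $w\nmid Q$, no such $\mathcal F$ separates $\red_w(s)$ from
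$\red_w(s')$. By Theorem \ref{separation}, the reductions agree at every prime
$w\nmid Q$ of $K_N$ of degree one with $\fN(w)\leq N^{2\beta}$.
As $(2N)^\beta\leq N^{2\beta}$, every prime occurring in $(\ast_{2N})$ lies above one of
these.
\end{proof}

\begin{prop}\label{kummer}
If $(\ast_N)$ holds for all large $N$, then $s_v=s_v'$ for every finite prime $v$
of $K$.
\end{prop}
\begin{proof}
Let $l$ be a prime number. The difference of $s$ and $s'$ is a cocycle $c_l$ of $G_K$
with values in $T_lJ$. Its class at $v$ is the Kummer class of
$[s_v-s_v']\in J(K_v)$. For $v\nmid Ql$, this class is unramified, and it is trivial
when $\red_v(s)=\red_v(s')$. The map $J(K_v)\to\prod_lH^1(K_v,T_lJ)$ is injective, so it
suffices to prove that $[c_l]=0$ for every $l$.

Fix $j$. The cocycle modulo $l^j$ defines a homomorphism from $G_K$ to the affine group
of $J[l^j]$. Let $M$ be the field which it cuts out. This field is unramified outside
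$Ql$. Let $N$ be large in terms of $M$, $Q$ and $l$. By Lemma \ref{chebotarev}, applied
with $Ql$, every $\sigma\in G(MK_N/K_N)$ is a Frobenius element at a prime $w\nmid Ql$
occurring in $(\ast_N)$. The cocycle is a coboundary on the decomposition group at $w$.
Hence it vanishes modulo $l^j$ at $\sigma$ whenever $\sigma$ acts trivially on $J[l^j]$.
Letting $j$ vary, we see that $c_l$ vanishes on the absolute Galois group of
$K_\infty(J[l^\infty])$, where $K_\infty=\bigcup_NK_N$.

Now $K_\infty=K_2(\mathbf J[2^\infty])$ is a pro-$2$ extension of $K_2$. It follows,
both for $l=2$ and for odd $l$, that $c_l$ vanishes on the absolute Galois group of
$K_2(\mathbf J[l^\infty])$. By Bogomolov's theorem \cite{Bogomolov}, the image of
$G_{K_2}$ in $\GL(T_l\mathbf J)$ contains a homothety $u\neq1$. As $u$ is central,
$u-1$ kills the restriction of $[c_l]$ to $K_2$. Thus $[c_l]$ is a torsion class.

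The torsion subgroup of $H^1(K,T_lJ)$ is $J(K)[l^\infty]$. It injects into the torsion
subgroup $J(K_v)[l^\infty]$ of $H^1(K_v,T_lJ)$ for every finite $v$.
We have seen that $[c_l]$ is trivial at some $v$. Therefore $[c_l]=0$.
\end{proof}

\begin{theorem}\label{main}
For every $g\geq2$ there are constants $c,\kappa$ with the following property.
Let $(K,X,Q)$ be an admissible triple of genus $g$ and $R\geq c\,[K:\bQ]\log Q$.
Let $\Omega$ be the set of primes $v\nmid Q$ of $K$ of degree one with
$R<\fN(v)\leq R^\kappa$. Then the map
\[
(\red_v)_{v\in\Omega}\colon\Sel(X)\longrightarrow\prod_{v\in\Omega}\cX(\bF_v)
\]
is injective.
\end{theorem}
\begin{proof}
Put $\kappa=2\beta$. Since $Q\geq2$, we can choose $c$, depending only on $g$, such that
$c\,[K:\bQ]\log Q\geq N_1$. Let $N$ be the least power of $2$ with $N\geq R$.
Then $N\leq R^2$. A prime $w$ occurring in $(\ast_N)$ satisfies
$\fN(w)\equiv1\bmod N$, so that $R<\fN(w)\leq R^\kappa$ and $w$ lies above $\Omega$.

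Hence, if $s$ and $s'$ have the same reductions on $\Omega$, then $(\ast_N)$ holds.
By Propositions \ref{propagate} and \ref{kummer}, their restrictions to the
decomposition group at every finite prime are conjugate. Porowski's local-global
principle \cite{Porowski1} states that two sections which are locally conjugate on a
set of primes of density one are conjugate. This completes the proof.
\end{proof}

\begin{cor}\label{count}
There is a constant $c'$, depending only on $g$, such that
\[
\#\Sel(X)\leq\exp\bigl(c'([K:\bQ]\log Q)^{\kappa+2}\bigr)
\]
for every admissible triple of genus $g$.
\end{cor}
\begin{proof}
Take $R=c\,[K:\bQ]\log Q$ in Theorem \ref{main}. Then $\#\Omega\leq[K:\bQ]R^\kappa$,
and $\#\cX(\bF_v)\leq(2g+2)R^\kappa$ for $v\in\Omega$ by the Weil bound.
\end{proof}

\begin{cor}\label{points}
Let $(K,X,Q)$ be an admissible triple of genus $g$. Any two distinct points of $X(K)$
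have different reductions at a prime $v\nmid Q$ with
$\fN(v)\leq(c\,[K:\bQ]\log Q)^\kappa$.
\end{cor}
\begin{proof}
The map $X(K)\to\Sel(X)$ is injective and compatible with reduction.
Apply Theorem \ref{main}.
\end{proof}

\begin{rem}
$(i)$ An adelic point which survives all finite \'etale descent obstructions comes from
a Selmer section (\cite{Harari-Stix}). Hence the bound of Corollary \ref{count} also
holds for the image of the finite descent set of $X$ in
$\prod_{v\nmid\infty}X(K_v)$.

\noindent
$(ii)$ Theorem \ref{liu} is used only in Lemma \ref{chebotarev}. The value of $\theta$
affects only the constants, but its uniformity in the field is essential.
The classical bound for the least prime in the Chebotarev density theorem is a power of
the discriminant. It is exponential in $[K_N:\bQ]$, and is too large for
Proposition \ref{propagate}.

\noindent
$(iii)$ Theorem \ref{main} does not show that a Selmer section comes from a rational
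point. It also leaves open whether an arbitrary infinite set of primes separates Selmer
sections (cf. \cite[\S 1]{Porowski2}).
\end{rem}

\end{document}
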